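# Cutoff for the switch chain on regular graphs up to linear degree, and on derangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the switch chain on $d$-regular graphs, bipartite graphs and digraphs has total variation cutoff for all $1\le d\le cn$, where $c>0$ is a constant, and we determine the cutoff time. The case $d=1$ includes the random transposition walk on derangements.

## 1. Introduction

Let $\Gamma$ be obtained from $K_n$ or $K_{n,n}$ by deleting a graph $F$ of maximum degree at most $\Delta$. Let $\Omega$ be the set of $d$-regular spanning subgraphs of $\Gamma$, assumed nonempty, and let $\pi$ be uniform on $\Omega$. Put
$$p=d/n,\qquad M=nd,$$
and let $m\in\{M/2,M\}$ be the number of edges of a graph in $\Omega$.

A *switch* of $X\in\Omega$ takes a 4-cycle of $\Gamma$ whose edges lie alternately inside and outside $X$, and exchanges the two pairs of edges. The *switch chain* $(X_t)$, with generator $L$, performs each available switch at rate $1/M$. It is reversible for $\pi$. Let $t_{\rm mix}(\delta)$ be its total variation mixing time from the worst initial state.

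**Theorem 1.** *For every $\Delta\ge0$ there is $c>0$ with the following property. If $n\to\infty$ and $1\le d=d(n)\le cn$, then for every fixed $\delta\in(0,1)$,*
$$t_{\rm mix}(\delta)=(1+o(1))\,\frac{\log n}{1-d/n}.$$

Chen and Saloff-Coste [2] showed that if the continuous-time versions of irreducible kernels $P_n$ have cutoff at times $t_n\to\infty$, then the kernels $(I+P_n)/2$ have cutoff at $2t_n$. This gives a discrete-time statement.

**Corollary 2.** *In the setting of Theorem 1, a $\frac12$-lazy chain that performs each available switch with probability $\varrho$, and otherwise holds, has cutoff at $\log n/(\varrho\,d(n-d))$ steps.*

Three examples follow.

- For $\Gamma=K_n$, the classical lazy switch chain on $d$-regular graphs [3, 15] has $\varrho\sim1/(3m^2)$. It has cutoff at $\frac34\,nd\log n/(1-d/n)$ steps.
- For $\Gamma=K_{n,n}$, the states are the binary matrices with all line sums $d$. Deleting a perfect matching from $\Gamma$ gives the $d$-regular digraphs.
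- In the latter case with $d=1$, the states are the derangements. Smith's lazy transposition walk [16] has cutoff at $n\log n$ steps.

### Previous results

Smith [16] developed a comparison theory for chains on different state spaces and used it to prove that the derangement walk mixes in $O(n\log^2n)$ steps. His motivation was the transposition walk on restricted permutations of Diaconis, Graham and Holmes [4]. The switch chain is also such a walk: it is the transposition walk on half-edges, restricted to simple graphs.

Polynomial mixing for regular degrees is due to Kannan, Tetali and Vempala [11], Cooper, Dyer and Greenhill [3], and Greenhill [10]. For arbitrary degrees it was recently proved in the bipartite case by Fu, Qin and Wang [7], and announced for graphs in [14].

The sharpest known bounds are for small degrees.

- For bipartite graphs, Tikhomirov and Youssef found the order of the spectral gap for $d$ up to a small power of $n$ [17]. They proved mixing in $O_d(n\log n)$ steps for fixed $d$ [18].
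- Robertson [15] proved a bound that, for regular graphs, is $O(d^2m\log m)$ steps when $d=O(n^{1/7})$. This settled the fixed-degree conjecture of Cooper, Dyer and Greenhill.
- Cutoff is known for $d=1$ and $F=\emptyset$, by Diaconis and Shahshahani [6] and Diaconis and Holmes [5]. Blumberg [1] proved it for a class of one-sided restrictions. These proofs use explicit spectra.

To my knowledge, cutoff was not known for any $d\ge2$ or for derangements, and the order of the mixing time was not known when $d\to\infty$. Theorem 1 settles both questions up to linear degree. It does not treat $d>cn$ or irregular degree sequences.

### Method

Section 3 proves an entropy inequality by the martingale method of Lu and Yau [13], which was applied to transpositions in [8, 9]. Blocked moves create errors, and we absorb these into neighbouring martingale increments, in the spirit of Lacker's entropy hierarchy [12]. Section 4 deduces the theorem for $d=n^{o(1)}$. It also shows, for all $d\le cn$, that it suffices to mix the graph with a small fraction of its edges deleted.

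Sections 5 and 6 treat this thinned graph. We observe $X_t$ through a noisy channel whose quality improves with time, and show that the observation never carries much information about $X_0$. As in Smith's approach, the estimates take place on a larger state space, here the set of all subgraphs of $\Gamma$.

**Conventions.** Constants $C$ depend only on $\Delta$ and on their subscripts. The constant $c$ is small and $n$ is large. We identify graphs with edge sets and write $X_e=\mathbf 1\{e\in X\}$. When $\Gamma\subset K_n$, we add all loops to $F$.

## 2. Spectral moments and the lower bound

Let $A$ be the symmetric adjacency matrix of $X$, and write $F$ also for the adjacency matrix of $F$. Let $J$ be the all-ones matrix when $\Gamma\subset K_n$, and the adjacency matrix of $K_{n,n}$ otherwise. Put
$$B=A-pJ,\qquad \bar A=J-A-F,\qquad \Phi_k=\operatorname{tr}B^{2k}.$$
Then $BJ=0$ and $\Phi_k\le2nd^{2k-1}$.

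Counting the switches that create or remove an edge gives
$$M\,LA=\bar A\circ(A\bar AA)-A\circ(\bar AA\bar A),$$
where $\circ$ is the entrywise product. If $F$ is replaced by $0$, the right side equals
$$d^2J-A^3-d(n-d)A=-d(n-d)B-B^3.$$
Therefore
$$LB=-(1-p)B-B^3/M+\Xi, \tag{1}$$
where
$$M\Xi=-F\circ(A(J-A)A)-\bar A\circ(AFA)+A\circ\big(FA(J-A)+\bar AAF\big).$$
The absolute row sums of $M\Xi$ are at most $Cd^2$, and its entries outside $F$ are $O(d)$. Hence
$$\|\Xi\|_{\rm op}\le Cp,\qquad \sum_{e\in\Gamma}\Xi_e^2\le Cp. \tag{2}$$

**Lemma 3.** *For $k\ge2$ we have $\mathbb E_x\Phi_k(X_t)\le e^{-kt}\Phi_k(x)+C_knd^k$ and $\pi(\Phi_k)\le C_knd^k$.*

*Proof.* A switch changes $B$ by a bounded matrix supported on four vertices. Expand the resulting change in $\Phi_k$. The terms of order at least two in this matrix are products of entries $(B^r)_{uv}$, with $u,v$ among the four vertices and with exponents summing to at most $2k-2$.

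Let $z$ be the largest value of $(B^{2k-2})_{uu}$ over the four vertices. The spectral theorem and Jensen's inequality give $|(B^r)_{uv}|\le z^{r/(2k-2)}$. So these terms total at most $C_k(1+z)$.

Switches meeting a given vertex have total rate at most $d$. By (1) and (2),
$$L\Phi_k\le-2k(1-p)\Phi_k+C_k\big(\operatorname{tr}|B|^{2k-1}+d\,\Phi_{k-1}+nd\big).$$
Young's inequality, applied to each eigenvalue, now gives $L\Phi_k\le-k\Phi_k+C_knd^k$. Both claims follow. ∎

**Proof of the lower bound in Theorem 1.** Write $\lambda=1-p$. Choose $x\in\Omega$ with $\Phi_3(x)\le Cnd^3$, and put
$$f(X)=|x\cap X|-pm=\sum_{e\in x}B_e.$$
Start the chain from $x$ or from $\pi$. By (1), (2), Cauchy–Schwarz and Lemma 3,
$$\mathbb E|(Lf+\lambda f)(X_t)|\le C\sqrt{mp}\le Cd\quad\text{for all }t.$$
In particular $\mathbb Ef(X_t)\le me^{-\lambda t}+Cd$.

Each edge is removed at rate at most $1$ and created at rate at most $p$. So $f$ jumps at rate at most $f+2pm$, and its jumps have size at most $2$. Variation of constants and the martingale isometry give
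$$\mathbb E\big|f(X_t)-e^{-\lambda t}f(X_0)\big|\le Cd+C\sqrt{me^{-\lambda t}}.$$
Starting from $\pi$ and letting $t\to\infty$, we get $\pi(|f|)\le Cd$. Starting from $x$ and taking $t=(1-\varepsilon)\lambda^{-1}\log n$, we get $f(X_t)\ge dn^\varepsilon/4$ with probability $1-o(1)$. The total variation distance at that time therefore tends to $1$. ∎

## 3. An entropy inequality

Let $\ell(a,b)=a\log(a/b)-a+b$. This function is convex and homogeneous, hence subadditive. It is within constant factors of $|a-b|\log(1+|a-b|/b)$. The function $x\log(1+x/b)$ increases in $x$, decreases in $b$, and changes by a bounded factor when either argument is doubled. It follows that
$$\ell(a,b')\le C\ell(a,b)+C\ell(b,b')\qquad\text{if } b\le2b', \tag{3}$$
$$\ell(a-a',b-b')\le C\ell(a,b)+C\ell(a',b')\qquad\text{if } a'\le a,\ b'\le b/2. \tag{4}$$
For all positive arguments we also have
$$\ell(a,b')\le C\ell(a,b)+C(1+a/b)\,\ell(b,b'). \tag{5}$$
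For $b\le 2b'$ this follows from (3). For $b>2b'$, use the identity $\ell(a,b')=\ell(a,b)+\ell(b,b')+(a-b)\log(b/b')$ and the bound $b\log(b/b')\le C\ell(b,b')$.

In this section $X\sim\pi$ and $h:\Omega\to(0,\infty)$. Put
$$\operatorname{Ent}(h)=\mathbb E\,\ell(h,\pi h),\qquad \mathcal E(h)=-\pi(h\,L\log h)=\frac1M\,\mathbb E\sum_{X'\sim X}\ell(h(X),h(X')),$$
where $X'\sim X$ means that the two graphs differ by a switch. For an edge set $U$ let $h_U=\pi(h\mid U\subset X)$. Reveal the edges of $X$ in uniformly random order, and let $U_k$ be the revealed set when $k$ edges remain hidden.

**Proposition 4.** *Let $d\le cn$.*

*(a) For $k\le m/2$, we have $\mathbb E\,\ell(h,h_{U_k})\le C\frac km\,\mathcal E(h)+\frac14\operatorname{Ent}(h)$.*

*(b) If $d\le n^{1/10}$, then $\operatorname{Ent}(h)\le C\,\mathcal E(h)$.*

*Proof.* Put $I_k=\mathbb E\,\ell(h_{U_{k-1}},h_{U_k})$. The chain rule gives
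$$\mathbb E\,\ell(h,h_{U_k})=\sum_{j\le k}I_j,\qquad \operatorname{Ent}(h)=\sum_{j\le m}I_j.$$
Fix a small constant $\theta\le1/100$, and let $k_0=\lceil4/\theta\rceil$.

An *arc* is an ordered pair of vertices, directed from left to right in the bipartite case. Given $U=U_k$, let $H=X\setminus U$. Let $\rho_a$ be the degree of $a$ in $H$, and let $K\in\{k,2k\}$ be the number of arcs of $H$. Both are determined by $U$.

A *proposal* is an ordered pair $(a,b),(u,v)$ of arcs of $H$. It is *legal* if $av,ub\notin X\cup F$, in which case it defines a switch. Each arc belongs to at most $Cd^2$ illegal proposals.

**Step 1: exceptional sets.** For $k>k_0$, call $U$ *good* if every vertex $a$ with $\rho_a>0$ satisfies
$$\rho_a^2\le\theta K,\qquad \sum_{v:\,av\in U\cup F}\rho_v\le\theta K.$$
For good $U$, each arc is the first arc of at most $4\theta K$ illegal proposals.

Let $b_k=\max_X\mathbb P(U_k\text{ is bad}\mid X)$. Suppose each edge of $X$ is assigned a set of at most $t$ other edges. The probability that some hidden edge has at least $j$ hidden edges in its set is at most $k(etk/(jm))^j$. Apply this to the first condition with $t=2d$ and $j=\lceil\sqrt{\theta k}/2\rceil$. Apply it to the second with $t=Cd^2$ and $j=\lceil\theta k/4\rceil$. For small $p$ we get
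$$b_k\le2k\,(C\sqrt p/\theta)^{\sqrt{\theta k}/2}.$$
Thus, for fixed $\theta$, the sum $\sum_{k>k_0}b_k$ tends to $0$ with $p$.

The conditional mean minimises the conditional expectation of $\ell(h,\cdot)$. So the contribution of bad sets to $I_k$ is at most
$$\mathbb E[\mathbf 1_{\rm bad}\,\ell(h,h_{U_k})]\le\mathbb E[\mathbf 1_{\rm bad}\,\ell(h,\pi h)]\le b_k\operatorname{Ent}(h). \tag{6}$$

Next consider $k=k_0$. Given $X$, except with probability $Ck_0^2p$, the hidden edges are disjoint and no two distinct endpoints of them are joined in $U\cup F$. In that case the completions of $U$ are all the perfect matchings of $K_{2k_0}$ or $K_{k_0,k_0}$. The switches between them form one of two fixed irreducible chains, which satisfy a modified log-Sobolev inequality with a constant depending only on $\theta$. Two given edges are both hidden with probability at most $k_0^2/m^2$. Treating the exceptional event as in (6), we obtain
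$$\sum_{k\le k_0}I_k\le C_\theta\,\mathcal E(h)/m+Ck_0^2\,p\operatorname{Ent}(h). \tag{7}$$

**Step 2: one increment.** Fix a good $U$, and write $\mathbb E_U$ for expectation given $U\subset X$. For $Z\ge0$ put
$$\ell[Z]=\ell(\mathbb E_UhZ,\;h_U\mathbb E_UZ),$$
which is subadditive in $Z$. The conditional contribution of $U$ to $I_k$ is $K^{-1}\sum_e\ell[H_e]$, where the sum is over arcs.

Fix an arc $e=(a,b)\notin U\cup F$ with $\rho_a\rho_b>0$. Let $N^-$ count the legal proposals with first arc $e$. Let $N^+$ count the legal proposals of the form $(a,v),(u,b)$. The corresponding counts of illegal proposals are
$$\bar N^-=KH_e-N^-,\qquad \bar N^+=\rho_a\rho_b-N^+.$$
Switching is a bijection between the graph–proposal pairs counted by $N^-$ and those counted by $N^+$. Hence $\mathbb E_UN^-=\mathbb E_UN^+$.

The same bijection shows that
$$\mathbb P_U(e\in H\mid W\subset H)\le2\rho_a\rho_b/K\le2\theta \tag{8}$$
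for any set $W$ of at most two other edges. Indeed, when $e\in H$, at least $K-4\theta K-4\ge K/2$ legal proposals remove $e$ and keep $W$.

A proposal $(a,v),(u,b)$ is illegal only if $ab\in H$, or $uv\in U\cup F$, or $uv\in H$. When $ab\notin H$, the pairs $av,ub,uv$ are distinct. So (8) gives
$$\mathbb E_U\bar N^+\le\rho_a\rho_b\Big(2\theta+\frac4{K^2}\sum_{(u,v)\in U\cup F}\rho_u\rho_v+2\theta\Big)\le8\theta\rho_a\rho_b.$$
Hence $\mathbb E_UhN^+\le h_U\rho_a\rho_b\le2h_U\mathbb E_UN^+$. Subadditivity, (3) and (4) now give
$$K\ell[H_e]\le\ell[\bar N^-]+\ell[N^-]\le\ell[\bar N^-]+C\ell(\mathbb E_UhN^-,\mathbb E_UhN^+)+C\ell[\bar N^+].$$

By the bijection and subadditivity, the middle term is at most $C\,\mathbb E_U\sum\ell(h(X),h(X'))$, summed over the switches counted by $N^-$. Sum over $e$ and average over $U$, using that two given edges are hidden with probability at most $k^2/m^2$. This gives
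$$I_k\le C\mathcal E(h)/m+CR_k+b_k\operatorname{Ent}(h),\qquad R_k=k^{-2}\,\mathbb E\Big[\mathbf 1_{\rm good}\sum_\sigma\ell[\chi_\sigma]\Big]. \tag{9}$$
Here $\chi_\sigma$ is the indicator that the quadruple $\sigma=(a,b,u,v)$ is an illegal proposal.

**Step 3: illegal proposals.** If $av$ or $ub$ lies in $U\cup F$, then $\chi_\sigma=H_{ab}H_{uv}$. Otherwise
$$\chi_\sigma=H_{ab}H_{uv}(H_{av}+H_{ub})-H_{ab}H_{uv}H_{av}H_{ub}.$$
By (4), $\ell[\chi_\sigma]$ is at most $C$ times the sum of $\ell[\mathbf 1_{W\subset H}]$ over the edge sets $W$ of these monomials.

List the distinct edges of such a $W$ as $w_1=ab,w_2,\dots$, and put $U^j=U\cup\{w_1,\dots,w_j\}$. Iterating (5) gives
$$\ell[\mathbf 1_{W\subset H}]\le C\sum_{j\le|W|}\mathbb E_U\Big[\mathbf 1_{W\subset H}\Big(1+\frac{h(X)}{h_{U^j}}\Big)\ell(h_{U^j},h_{U^{j-1}})\Big].$$
Group these terms according to $j$, $X$, $U'=U^{j-1}$ and $w=w_j$. We use three facts.

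- The number of terms in a group is at most $C\theta k$ when $j=1$, by goodness. It is at most $Cd^2$ when $j\ge2$, since $\sigma$ contains $w$, has $ab,uv\in X$, and has $av$ or $ub$ in $X\cup F$.
- We have $\mathbb P(U_k=U\mid X)\le\big(\frac k{m-k+1}\big)^{j-1}\,\mathbb P(U_{k-j+1}=U'\mid X)$.
- For $U'=U_i$, we have $\mathbb E\sum_{w\in X\setminus U'}\big(1+h(X)/h_{U'\cup w}\big)\ell(h_{U'\cup w},h_{U'})=2iI_i$.

Together they give
$$R_k\le C\theta I_k+\frac{Cd^2}k\sum_{j=1}^3\Big(\frac k{m-k+1}\Big)^jI_{k-j}. \tag{10}$$
For $k\le m/2$, the coefficients of $I_{k-j}$ are at most $Cp$. Hence $\sum_{k_0<k\le m/2}R_k\le C(\theta+p)\operatorname{Ent}(h)$. Sum (9), add (7), and choose first $\theta$ and then $c$ small. This proves (a).

For (b), the coefficients of $I_{k-j}$ in (10) are at most $Cd^2m^{-1/4}=o(1)$ whenever $k\le m-m^{3/4}$. For larger $k$, use $\ell[\chi_\sigma]\le\mathbb E_U[\chi_\sigma\ell(h,h_U)]$ and $\sum_\sigma\chi_\sigma\le Ckd^2$. These give $R_k\le C(d^2/m)\operatorname{Ent}(h)$, so the larger $k$ contribute at most $Cd^2m^{-1/4}\operatorname{Ent}(h)$ in total. Summing (9) over all $k>k_0$ and adding (7) proves (b). ∎

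## 4. Two consequences

### The upper bound when $d=n^{o(1)}$

We use the $L^2$ estimates of [6, 5]. Consider either of the following walks:

- the random transposition walk on $S_m$, with the two positions chosen independently;
- the walk on perfect matchings of $2m$ points that moves to a uniformly chosen neighbour.

For fixed $\varepsilon>0$ and large $m$, after any $k\ge k_1=(1+\varepsilon)\frac m2\log m$ steps, the density of the walk has squared $L^2$ norm at most $2$.

Give each vertex $d$ half-edges, and run the appropriate walk on pairings of half-edges, with each move at rate $1/M$. Suppressing all moves that do not project to switches gives a lift of the switch chain. Every graph in $\Omega$ has the same number of lifts.

The suppressed moves have total rate at most $Cd^2$. So the path law of the lift on $[0,t]$ has density at most $e^{Cd^2t}$ with respect to that of the unrestricted walk.

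Take $t=(1+2\varepsilon)\log m$. The lift jumps at rate $(1-o(1))m/2$, so with probability $1-o(1)$ it makes at least $k_1$ jumps. Conditioned on this event, its density at time $t$ has squared $L^2$ norm at most $8e^{2Cd^2t}$. The conditioned law of $X_t$ therefore has relative entropy at most $Cd^2\log m$. (A relative entropy estimate plays a similar role in [15].)

By Proposition 4(b), entropy then decays at rate at least $1/C$. Hence
$$t_{\rm mix}(\delta)\le(1+2\varepsilon)\log m+C\log(d^2\log m)+C_\delta.$$
This proves Theorem 1 when $d=n^{o(1)}$.

### Mixing a thinned graph suffices

Let $\mu^\eta$ be the law of a sample from $\mu$ after each edge is deleted independently with probability $\eta$.

**Proposition 5.** *Let $d\le cn$ and $0<\eta\le1/8$. Suppose that, for every initial law, the law $\mu_T$ of $X_T$ satisfies $\|\mu_T^\eta-\pi^\eta\|_{\rm TV}\le\delta$. Then for every initial law and every $\tau>0$,*
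$$\|\mu_{T+\tau}-\pi\|_{\rm TV}^2\le C\Big(\delta+\frac{\eta\log n}\tau\Big).$$

*Proof.* Let $U$ be the thinning of $X\sim\pi$. The number of deleted edges has mean $\eta m$, and it exceeds $m/2$ with probability at most $1/4$. By Proposition 4(a), every $f>0$ satisfies
$$\mathbb E\ell(f,f_U)\le C\eta\mathcal E(f)+\tfrac12\mathbb E\ell(f,1).$$
Since $\mathbb E\ell(f,1)=\mathbb E\ell(f,f_U)+\mathbb E\ell(f_U,1)$, we get
$$\mathbb E\ell(f,1)\le2\,\mathbb E\ell(f_U,1)+C\eta\,\mathcal E(f). \tag{11}$$

We apply (11) to a damped version of the density $h_t=\mu_t/\pi$. By continuity we may assume that the initial law has full support. Put
$$w(s)=\frac{16s}{\max(16,\log s)}.$$
This function is increasing and concave, and $w(s)/s$ is nonincreasing. Define $\varphi$ by $\varphi''(s)=w(s)/s^2$ and $\varphi(1)=\varphi'(1)=0$. For $a>b$,
$$(w(a)-w(b))\log\frac{w(a)}{w(b)}\le\frac{w(a)}a(a-b)\log\frac ab\le(a-b)(\varphi'(a)-\varphi'(b)).$$
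Thus $\mathcal E(w(h_t))\le-\frac d{dt}\mathbb E\varphi(h_t)$.

We have $0\le\varphi(s)\le C+Cs\log\log(s+e^{16})$ and $h_t\le2^{n^2}$. So $\mathbb E\varphi(h_T)\le C\log n$. Therefore there is $t\in[T,T+\tau]$ at which $h=h_t$ and $f=w(h)$ satisfy
$$\mathcal E(f)\le C\tau^{-1}\log n.$$

By the Markov property the hypothesis also holds at time $t$, so $\mathbb E|h_U-1|\le2\delta$. Concavity gives $f_U\le w(h_U)$. We bound $\ell(f_U,1)$ in two cases.

- If $f_U>1$, then $\ell(f_U,1)\le(w(h_U)-1)\log w(h_U)\le16(h_U-1)$.
- If $f_U\le1$, then $\ell(f_U,1)\le1-f_U\le|1-h_U|+h_U-f_U$.

Hence $\mathbb E\ell(f_U,1)\le32\delta+\mathbb E(h-f)$.

Now $h=f$ unless $h>e^{16}$, and in that case $\ell(f,1)\ge\frac14f\log h=4h$. So $\mathbb E(h-f)\le\frac14\mathbb E\ell(f,1)$. Substituting in (11) gives
$$\mathbb E\ell(f,1)\le C(\delta+\eta\tau^{-1}\log n).$$
Finally,
$$\|\mu_{T+\tau}-\pi\|_{\rm TV}\le\mathbb E(1-h)_+\le\mathbb E(1-f)_+\le\sqrt{2\,\mathbb E\ell(f,1)}.\qquad∎$$

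## 5. Noisy observations

By passing to subsequences, we may now assume that $d\ge n^{\delta_0}$ for a fixed $\delta_0>0$. Fix $\eta\in(0,1/16)$, and then fix $\varepsilon>0$ small in terms of $\eta$.

### 5.1 Setup

Choose $x_+,x_-\in\Omega$. Let $\xi$ be a uniform sign, start the chain from $x_\xi$, and write $X=X_t$. Given $(\xi,X)$, form $Y\subset\Gamma$ by including edges independently: each edge of $X$ with probability $q_1$, and each other edge with probability $q_0<q_1$. Put
$$\alpha=q_1-q_0,\quad q=q_0+\alpha p,\quad \beta=\frac{q_0}{1-q_0},\quad \beta'=\frac{q_1}{1-q_1},\quad \gamma=\beta'-\beta.$$
The conditional odds that $e\in Y$ are $\Lambda_e=\beta+\gamma X_e$. Throughout this section we assume
$$0<q_0\le\varepsilon p\le q,\qquad q_1\le1-\eta. \tag{12}$$

Define
$$g(Y)=\mathbb E[\xi\mid Y],\qquad G(Y)=(\xi-g(Y))^2,\qquad R(t,q_0,q_1)=\mathbb E\,G(Y).$$
The total variation distance between the two conditional laws of $Y$ is $\mathbb E|g|$, and
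$$1-R\le\mathbb E|g|\le\sqrt{1-R}. \tag{13}$$
Since $g$ minimises the mean square error, derivatives of $R$ can be computed with $g$ held fixed.

For edge sets $I,V,W$, write
$$O_I=\mathbf 1\{Y\cap I=\emptyset\},\qquad S_Vf(Y)=f(Y\cup V),\qquad D_V=S_Vg-g,\qquad \Lambda_W=\prod_{e\in W}\Lambda_e.$$
Every function $f(\xi,X,Y)$ satisfies
$$\mathbb E[Y_ef]=\mathbb E[O_e\Lambda_eS_ef]. \tag{14}$$
Since $\xi-g$ is orthogonal to all functions of $Y$, (14) gives $\mathbb E[O_W\Lambda_W(\xi-S_Wg)\psi(Y)]=0$ for every $\psi$. Expanding the squares around $\xi-S_Wg$, we get, for $V,V',W\subset I$,
$$\mathbb E\big[\psi\,O_I\Lambda_W(S_{V'}-S_V)G\big]=\mathbb E\big[\psi\,O_I\Lambda_W\{(D_{V'}-D_W)^2-(D_V-D_W)^2\}\big]. \tag{15}$$

Put
$$\mathcal D_-=\sum_e\mathbb E[O_e\Lambda_eD_e^2],\qquad \mathcal D_+=\sum_e\mathbb E[O_eD_e^2],\qquad \mathcal D=\mathcal D_-+q\mathcal D_+.$$
By (14) and (15), deleting the edges of $Y$ at unit rate increases $R$ at rate $\mathcal D_-$. Inserting absent edges at unit rate increases it at rate $\mathcal D_+$. Thus, at fixed $t$ and for real $a,b$,
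$$\dot q_i=-aq_i+b(1-q_i)\ \ (i=0,1)\quad\Longrightarrow\quad\dot R=a\mathcal D_-+b\mathcal D_+. \tag{16}$$
Our aim is to bound $\partial_tR$ below by a multiple of $\mathcal D$.

**Typical behaviour.** Put $Z_e=\beta Y_e/\Lambda_e$. Then $Z_e\le Y_e$, and $Z_e=1$ for $e\in Y\setminus X$. Since $nq\ge\varepsilon n^{\delta_0}$, Chernoff's bound shows that with probability $1-O(n^{-100})$ every vertex $v$ satisfies
$$\sum_{e\ni v}Y_e\sim nq,\quad \sum_{e\ni v}O_e\Lambda_e\sim nq,\quad \sum_{e\ni v}Z_e\le2\varepsilon d,\quad \sum_{e\ni v}O_eX_e\le2(1-q_1)d. \tag{17}$$
The asymptotics are uniform under (12). If $t\ge\frac14\log n$, Lemma 3 with a large fixed $k$ shows that, with probability $1-O(n^{-100})$,
$$\|B\|_{\rm op}\le\varepsilon d. \tag{18}$$
Since $|g|\le1$, every sum below to which we apply (17) or (18) is deterministically $O(n^{10})$. The exceptional events therefore contribute $O(n^{-90})$, and we suppress this error in the proofs.

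Write $e\sim f$ when $e,f$ are distinct edges of $\Gamma$ that share a vertex. Define, summing over ordered pairs,
$$\mathcal S=\frac1n\sum_{e\sim f}\mathbb E\big[O_{\{e,f\}}\Lambda_e(D_e-D_f)^2\big].$$

**Lemma 6.** $\mathcal S\ge(2-Cq-C_\eta\sqrt\varepsilon)\,\mathcal D-n^{-3}$.

*Proof.* Write $\mathcal S$ as a sum over vertices $v$ and edges $e,f\ni v$. We may include $e=f$, since those terms vanish. Expand the square. By (17), the two square terms contribute at least $(2-Cq-o(1))\mathcal D$.

Put $w_v=\sum_{f\ni v}O_fD_f$, a function of $Y$. The cross term is $-\frac2n\sum_v\kappa_v$, where by orthogonality
$$\kappa_v=\mathbb E\Big[w_v\sum_{e\ni v}O_e\Lambda_eD_e\Big]=\mathbb E\Big[w_v(\xi-g)\sum_{e\ni v}O_e\Lambda_e\Big].$$
We have $\sum_{e\ni v}X_e=d$ and $\gamma X_eY_e=\beta'(Y_e-Z_e)$. Therefore $\sum_{e\ni v}O_e\Lambda_e$ equals $\beta'\sum_{e\ni v}Z_e$ plus a function of $Y$. Also, by (14),
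$$\mathbb E\big[w_vZ_e(\xi-g(Y\setminus e))\big]=\beta\,\mathbb E\big[O_e(\xi-g)S_ew_v\big]=0.$$
It follows that
$$\kappa_v=-\beta'\,\mathbb E\Big[w_v\sum_{e\ni v}Z_e\big(g(Y)-g(Y\setminus e)\big)\Big].$$
Cauchy–Schwarz, (14) and (17) give
$$\frac2n\sum_v|\kappa_v|\le C\beta'\sqrt{\varepsilon p\,\mathcal D_+\mathcal D_-}\le C\beta'\sqrt{\varepsilon p/q}\;\mathcal D.$$
Since $q\ge q_1p$ and $\beta'\le q_1/\eta$, this is at most $C_\eta\sqrt\varepsilon\,\mathcal D$. ∎

### 5.2 Weak observations

**Proposition 7.** *Suppose $q_0=\varepsilon p$ and $s:=\alpha^2/q_0\le\sqrt\varepsilon$. Then*
$$\partial_tR\ge(1-p-C_\eta\sqrt\varepsilon)\,\mathcal D-C\sqrt s\,\big(1+\sqrt M e^{-t}\big)-n^{-2}.$$

*Proof.* For fixed $\xi$ and $x\in[0,1]^\Gamma$, let $\Psi(x)$ be the expectation of $G$ when each edge $e$ is present independently with probability $q_0+\alpha x_e$. Then $\Psi$ is multilinear, and $\partial_tR=\mathbb E[L\Psi(X)]$. Bessel's inequality in the product basis, with $0\le G\le4$ and $q_i(1-q_i)\ge q_0/2$, gives
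$$\sum_V(2s)^{-|V|}(\partial_V\Psi(X))^2\le16. \tag{19}$$

We compare $L$ with $L'=(1-p)(L_1-L_2)$, where
$$L_1\Psi(x)=\frac1{2n}\sum_{e\sim f}\big(\Psi(x^{ef})-\Psi(x)\big),\qquad L_2\Psi(x)=-\sum_e(x_e-p)\,\partial_e\Psi(x).$$
Here $x^{ef}$ is $x$ with coordinates $e$ and $f$ exchanged. Exchanging two coordinates of $X$ amounts to exchanging those of $Y$, so $\mathbb EL_1\Psi=\mathcal S$ by (14) and (15). By (16), $\mathbb EL_2\Psi=(1-q)\mathcal D_-+q\mathcal D_+\le\mathcal D$. Since $q\le\sqrt\varepsilon$, Lemma 6 gives
$$\mathbb EL'\Psi\ge(1-p-C_\eta\sqrt\varepsilon)\mathcal D-n^{-2}.$$

Multilinear Taylor expansion gives $(L-L')\Psi=\sum_{V\ne\emptyset}r_V\,\partial_V\Psi$. There are three kinds of coefficient.

1. For $V=\{e\}$, the coefficient in $L_1$ is $-2B_e+O(X_e/n)$. By (1),
$$r_e=-(B^3)_e/M+\Xi_e+O(X_e/n).$$
2. For $V=\{ab,av\}$, the coefficient vanishes unless exactly one of the two edges, say $ab$, lies in $X$. In that case the coefficient in $L'$ is $-(1-p)/n$, and the coefficient in $L$ is $-(d-(A^2+FA)_{bv})/M$. Since $(A^2)_{bv}=pd+(B^2)_{bv}$,
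$$r_V=(B^2+FA)_{bv}/M.$$
3. Every other $V$ with $r_V\neq0$ lies in one or two alternating 4-cycles. There are at most $CM^2$ such sets, and each has $|r_V|\le2/M$.

By (2) and Lemma 3,
$$\mathbb E\sum_Vr_V^2\le C+\frac C{M^2}\,\mathbb E[\Phi_3+d\,\Phi_2]\le C(1+Me^{-2t}).$$
Cauchy–Schwarz and (19) complete the proof. ∎

### 5.3 Strong observations

**Proposition 8.** *Suppose $\alpha^2\ge\varepsilon^{3/2}p$ and $t\ge\frac14\log n$. Then*
$$\partial_tR\ge(1-q_1)(1-Cp-C_\eta\sqrt\varepsilon)\,\mathcal D-n^{-2}.$$

*Proof.* Call a quantity *negligible* if its absolute value is at most
$$\big(Cp(1-q_1)+C_\eta\sqrt\varepsilon\big)\mathcal D+Cn^{-3}.$$
The hypotheses give
$$\beta\le\min(\gamma,2\varepsilon p,2q),\qquad \beta\le\Lambda_e\le2\gamma\le2/\eta,\qquad \alpha\le\gamma(1-q_1)\le q_1.$$
Put $r=2nq$. Since $r\le2(\alpha+\varepsilon)d$, we also have
$$(\gamma^{-1}+\gamma^{-2})\,r^2/M\le Cp(1-q_1)+C\sqrt\varepsilon. \tag{20}$$

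Let $\mathcal P$ be the set of nonbacktracking walks $b,a,v,u$ in $\Gamma$. Label the pairs
$$1=ab,\qquad 2=av,\qquad 3=vu,\qquad 4=ub.$$
Let $\mathcal C\subset\mathcal P$ consist of the walks with $ub\in\Gamma$, which close into 4-cycles. The remaining walks have $ub\in F$. Write $\langle f\rangle_{\mathcal A}=M^{-1}\sum_{\mathcal A}\mathbb Ef$.

**Step 1: three congestion bounds.** For $V,W\subset\{1,2,3,4\}$ put
$$N(W,V)=\langle O_{W\cup V}\Lambda_WD_V^2\rangle.$$
The sum is over $\mathcal P$ if the label $4$ is unused, and over $\mathcal C$ otherwise. We claim that the following are negligible:

- **(A)** $\beta N(W,V)$, if $\emptyset\ne W\subset\{1,3\}$ and $|V\setminus W|\le2$;
- **(B)** $(\gamma^{-1}+\gamma^{-2})N(W,V)$, if $|W|=3$ and $V\subset W$;
- **(C)** $\gamma^{-2}N(123,4)$ and $\gamma^{-1}N(123,24)$, and the same quantities with $2$ and $4$ interchanged.

To prove this, telescope $D_V$ by adding the edges of $V$ one at a time, starting with those in $W$, and apply Cauchy–Schwarz. In the term that adds the edge $e$, apply (14) to each edge added before $e$. For such an edge in $W$, this turns the factor $O\Lambda$ into $Y$. For such an edge outside $W$, it turns $\beta O$ into $Z$.

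The resulting term is $O_e\Lambda_eD_e^2$ if $e\in W$, and $O_eD_e^2$ otherwise. It is multiplied by weights $Y$, $O\Lambda$ or $Z$ on some of the other edges. By (17), the sum of a weight over the edges at a vertex is at most $r$ for $Y$ and $O\Lambda$, and at most $2\varepsilon d$ for $Z$.

Now fix $e$ and sum over the two remaining vertices. With no weights the sum is at most $Cn^2$. With one weight it is at most $Cn$ times the bound on its vertex sums. With two weights it is at most $C$ times the product of their two bounds.

For (A), bound any unneeded weights by $C_\eta$. An edge of $W$ contributes at most $C_\eta\beta n^2\mathcal D_-/M$. The first edge outside $W$ contributes at most $C_\eta\beta nr\mathcal D_+/M$. The second contributes at most $C_\eta\varepsilon dr\mathcal D_+/M$. Each of these is at most $C_\eta\varepsilon\mathcal D$.

For (B), every term has two weights, so $N(W,V)\le Cr^2\mathcal D_-/M$. Now use (20).

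For (C), the term that adds edge $2$ is covered by (B). In the term that adds edge $4=ub$, the coefficient of $O_4D_4^2$ is at most
$$\frac C{\gamma M}\sum_{a,v}(O_1\Lambda_1)\,\omega_2\,(O_3\Lambda_3),\qquad\text{where }\omega_2=O_2\Lambda_2/\gamma\ \text{ or }\ \omega_2=Y_2.$$
Use $\Lambda_1\Lambda_3\le\beta\Lambda_1+\beta\Lambda_3+\gamma^2X_1X_3$. The first two terms contribute at most $C\beta$ times the left side of (20), and $\beta\le 2q$.

In the third term, $a$ and $v$ range over sets of size at most $h=2(1-q_1)d$, and $\omega_2\le X_2+Z_2+\beta/\gamma$. By (17) and (18), this term contributes at most
$$\frac{C\gamma}M\Big(ph^2+\varepsilon dh+\frac\beta\gamma h^2\Big)\le Cq\big(p(1-q_1)+\varepsilon\big).$$
Here we used $\gamma(1-q_1)p\le q$. Multiplying by $\mathcal D_+$ proves (C).

**Step 2: expanding the generator.** Each switch corresponds to four elements of $\mathcal C$. A switch does not change the conditional probability that $Y$ avoids its four edges. Therefore
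$$\partial_tR=\tfrac14\big\langle O_{1234}\,X_1X_3(1-X_2)(1-X_4)\,\mathcal TG\big\rangle_{\mathcal C},$$
where
$$\begin{aligned}\mathcal T={}&(1+\beta S_1)(1+\beta'S_2)(1+\beta S_3)(1+\beta'S_4)\\&-(1+\beta'S_1)(1+\beta S_2)(1+\beta'S_3)(1+\beta S_4).\end{aligned}$$
Rotating the labels by one step changes the sign of $\mathcal T$, so the monomial $X_1X_2X_3X_4$ contributes zero. Put $Q=X_1X_3(1-X_2-X_4)$. Expanding $\mathcal T$ and using rotation by two steps, we get
$$\begin{aligned}2\partial_tR=\Big\langle O_{1234}\,Q\Big[&\gamma(S_2-S_1)+\tfrac12\gamma(\beta+\beta')(S_{24}-S_{13})\\&+\gamma\beta\beta'(S_{124}-S_{123})\Big]G\Big\rangle_{\mathcal C}.\end{aligned} \tag{21}$$

Substitute $X_i=(\Lambda_i-\beta)/\gamma$ and expand into monomials $z\Lambda_W$ with constant coefficients $z$. Say that $z\Lambda_W$ is *dominated* by $z'\Lambda_{W'}$ if $|z|\Lambda_W\le Cz'\Lambda_{W'}$ pointwise. By (15), such a monomial multiplying $(S_{V'}-S_V)G$ contributes at most
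$$Cz'\big(N(W',V)+N(W',V')+N(W',W)\big)$$
in absolute value. We apply this to the three terms of (21).

- In the third term, all monomials are dominated by $\beta\Lambda_{13}$. They are negligible by (A).
- In the second term, the monomials arising from $X_1X_3X_2$ and $X_1X_3X_4$ are dominated by $\Lambda_{123}/\gamma$ and $\Lambda_{134}/\gamma$. They are negligible by (B) and (C). The rest is a bounded positive multiple of $\Lambda_{13}-\beta\Lambda_1-\beta\Lambda_3+\beta^2$. By (15), the monomial $\Lambda_{13}$ contributes a nonnegative amount. The other three are negligible by (A).
- In the first term, the monomials arising from $X_1X_3X_2$ and $X_1X_3X_4$ are dominated by $\Lambda_{123}/\gamma^2$ and $\Lambda_{134}/\gamma^2$. They are negligible by (B) and (C).

Thus, up to a negligible error,
$$2\partial_tR\ge\mathcal M_0:=\gamma\langle O_{1234}X_1X_3(S_2-S_1)G\rangle_{\mathcal C}.$$

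**Step 3: using the degree constraint.** Define
$$\mathcal M_1=\gamma\langle O_{12}X_1(X_3-Y_3)(S_2-S_1)G\rangle_{\mathcal P}.$$
Write $X_3-Y_3=O_3X_3-Y_3(1-X_3)$, and insert $1=O_4+Y_4$ on $\mathcal C$. By (14),
$$\begin{aligned}\mathcal M_1-\mathcal M_0={}&\gamma\langle O_{1234}X_1X_3\Lambda_4(S_{24}-S_{14})G\rangle_{\mathcal C}\\&-\gamma\beta\langle O_{123}X_1(1-X_3)(S_{23}-S_{13})G\rangle_{\mathcal P}\\&+\gamma\langle O_{123}X_1X_3(S_2-S_1)G\rangle_{\mathcal P\setminus\mathcal C}.\end{aligned}$$
The monomials in the first line are dominated by $\Lambda_{134}/\gamma$, so (B) and (C) apply. Those in the second line are dominated by $\beta\Lambda_1$, so (A) applies.

Those in the third line are dominated by $\Lambda_{13}/\gamma$. Here $ub\in F$, so fixing either of $u,b$ leaves at most $C$ choices for the other. Repeating the count of Step 1, and using $q\le2\gamma$, bounds this line by
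$$\frac{Cr}{\gamma M}\mathcal D_-+\frac{Cr}M\mathcal D_+\le\frac Cd\,\mathcal D.$$
Hence $\mathcal M_1-\mathcal M_0$ is negligible.

Now sum over $u$ in $\mathcal M_1$. Put $h_v=d-\deg_Y(v)$. When $O_2=1$, we have $\sum_u(X_3-Y_3)=h_v-X_2$. The part containing $X_1X_2$ cancels on interchanging the labels $1$ and $2$. Since $h_v$ is a function of $Y$, (15) gives
$$\mathcal M_1=\frac1M\sum_{b,a,v}\mathbb E\Big[O_{12}h_v\big\{\Lambda_1(D_2-D_1)^2-\beta(D_2^2-D_1^2)\big\}\Big].$$
By (17), $h_v=d-nq+o(d)\ge(1-q_1-2\varepsilon)d$ uniformly in $v$. The first part of $\mathcal M_1$ is therefore at least $(1-q_1-2\varepsilon)\mathcal S$. The second part equals
$$-\frac\beta M\sum_{b,a,v}\mathbb E\big[O_{12}(h_v-h_b)D_2^2\big]=o(1)\,\beta\mathcal D_+,$$
which is negligible. Lemma 6, together with $q\le2p$ and $1-q_1\ge\eta$, completes the proof. ∎

## 6. The upper bound for large degrees

Put
$$\lambda_1=1-p-C_\eta\sqrt\varepsilon,\qquad \lambda_2=\lambda_1-Cp,$$
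with constants large enough for both Propositions 7 and 8. The constant multiplying $p$ does not depend on $\eta$. So we can fix $c$ independently of $\eta$ such that $\lambda_2\ge1/2$ for all sufficiently small $\varepsilon$.

We now let the observation parameters change with time, and follow $R$ along this path. The path does not depend on $x_\pm$.

**Start.** At time $0$, take $q_0=\varepsilon p$ and $s=\alpha^2/q_0=1/(M\log^4n)$. The two laws of $Y$ are product measures with relative entropy at most $CMs=o(1)$. By Pinsker's inequality and (13), $R=1-o(1)$.

**Stage 1.** Keep $q_0$ fixed and let $\dot\alpha=\lambda_1\alpha$, until $s=\sqrt\varepsilon$. This takes time
$$T_1=\frac{\log M}{2\lambda_1}+O(\log\log n)\ge\tfrac14\log n.$$
By (16), the change of parameters decreases $R$ at rate
$$\lambda_1\big((1-q_0)\mathcal D_-+q_0\mathcal D_+\big)\le\lambda_1\mathcal D.$$
By Proposition 7, the total decrease of $R$ during this stage is at most
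$$\int_0^{T_1}\Big(C\sqrt{s(t)}\,\big(1+\sqrt Me^{-t}\big)+n^{-2}\Big)dt\le C\varepsilon^{1/4}+\frac{CT_1}{\log^2n}=C\varepsilon^{1/4}+o(1).$$

**Stage 2.** Now $\alpha^2=\varepsilon^{3/2}p$, so Proposition 8 applies. Keep $q_0$ fixed and let $\dot\alpha=\lambda_2(1-q_1)\alpha$, until $q_1=1-\eta$. This takes time
$$T_2=\frac{\log(1/p)}{2\lambda_2(1-q_0)}+O_{\eta,\varepsilon}(1)=\frac{\log(1/p)}{2\lambda_1}+O_{\eta,\varepsilon}(1),$$
because $p\log(1/p)\le1$. By (16) and Proposition 8, $R$ decreases by $o(1)$.

**Stage 3.** Let $\dot q_i=-\frac14\eta p\,(1-q_i)$ for $i=0,1$, until $q_0=0$. This takes time $O(\varepsilon/\eta)$. During this stage $\alpha\ge1/2$ and $q\ge p/2$, so $\frac14\eta p\le\lambda_2(1-q_1)q$. By (16) and Proposition 8, $R$ again decreases by $o(1)$. The function $R$ is continuous at $q_0=0$.

At the end, $Y$ is the current graph with each edge deleted independently with probability $\eta'=\eta/(1-\varepsilon p)\le2\eta$. Since $M/p=n^2$, the total time is
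$$T=\frac{\log n}{\lambda_1}+O(\log\log n),$$
and at that time $R\ge1-C\varepsilon^{1/4}-o(1)$.

By (13), the thinned laws at time $T$ from any two initial states are within $C\varepsilon^{1/8}+o(1)$ in total variation. By convexity the same holds for any two initial laws, and one of these may be $\pi$. Proposition 5 with $\tau=\sqrt\eta\log n$ gives, for every initial law,
$$\|\mu_{T+\tau}-\pi\|_{\rm TV}^2\le C\big(\varepsilon^{1/8}+\sqrt\eta\big)+o(1).$$
Choosing first $\eta$ and then $\varepsilon$ arbitrarily small, we obtain
$$t_{\rm mix}(\delta)\le(1+o(1))\frac{\log n}{1-p}$$
for every fixed $\delta\in(0,1)$. In particular the chain is irreducible for large $n$, as Corollary 2 requires. Together with Sections 2 and 4, this proves Theorem 1. ∎

## References

1. O. Blumberg, *Cutoff for the transposition walk on permutations with one-sided restrictions*, arXiv:1202.4797.
2. G.-Y. Chen and L. Saloff-Coste, *Comparison of cutoffs between lazy walks and Markovian semigroups*, J. Appl. Probab. 50 (2013); arXiv:1304.4587.
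3. C. Cooper, M. Dyer and C. Greenhill, *Sampling regular graphs and a peer-to-peer network*, Combin. Probab. Comput. 16 (2007).
4. P. Diaconis, R. Graham and S. Holmes, *Statistical problems involving permutations with restricted positions*, IMS Lecture Notes Monogr. Ser. 36 (2001).
5. P. Diaconis and S. Holmes, *Random walks on trees and matchings*, Electron. J. Probab. 7 (2002).
6. P. Diaconis and M. Shahshahani, *Generating a random permutation with random transpositions*, Z. Wahrsch. Verw. Gebiete 57 (1981).
7. W. Fu, Q. Qin and G. Wang, *Spectral gap for the binary fixed-margin swap chain*, arXiv:2606.22636.
8. F. Gao and J. Quastel, *Exponential decay of entropy in the random transposition and Bernoulli–Laplace models*, Ann. Appl. Probab. 13 (2003).
9. S. Goel, *Modified logarithmic Sobolev inequalities for some models of random walk*, Stochastic Process. Appl. 114 (2004).
10. C. Greenhill, *A polynomial bound on the mixing time of a Markov chain for sampling regular directed graphs*, Electron. J. Combin. 18 (2011).
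11. R. Kannan, P. Tetali and S. Vempala, *Simple Markov-chain algorithms for generating bipartite graphs and tournaments*, Random Structures Algorithms 14 (1999).
12. D. Lacker, *Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions*, Probab. Math. Phys. 4 (2023).
13. S. L. Lu and H.-T. Yau, *Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics*, Comm. Math. Phys. 156 (1993).
14. OpenAI, *Polynomial mixing of the switch chain for every graphical degree sequence*, preprint (2026), github.com/openai/math.
15. S. J. Robertson, *Mixing times of switch chains via high-dimensional expansion*, arXiv:2610.09506.
16. A. Smith, *Comparison theory for Markov chains on different state spaces and application to random walk on derangements*, arXiv:1301.7357.
17. K. Tikhomirov and P. Youssef, *Sharp Poincaré and log-Sobolev inequalities for the switch chain on regular bipartite graphs*, Probab. Theory Related Fields 185 (2023).
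18. K. Tikhomirov and P. Youssef, *Regularized modified log-Sobolev inequalities, and comparison of Markov chains*, arXiv:2206.12477.
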